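\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb{A}}\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbL}{\mathbb{L}}\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbP}{\mathbb{P}}\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\mcC}{\mathcal{C}}\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcL}{\mathcal{L}}\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\Mac}{\mathsf{M}}\newcommand{\bq}{\mathbf{q}}
\newcommand{\udim}{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Quot}{Quot}\DeclareMathOperator{\Exp}{Exp}

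\begin{document}

\begin{abstract}
We compute the generating function for pyramid partitions of any length whose
bricks are coloured in a doubly periodic pattern. For the colourings beyond the
reach of the known product formulas, it is an explicit product of MacMahon
functions times a series read off from a cluster scattering diagram. The same
holds for the molten crystals of every consistent brane tiling whose polygon has
an interior lattice point. The main step is a proof, for all such tilings, of
the attractor conjecture of Mozgovoy--Pioline and Descombes. It works by
comparing a stable module with a dimer cover of maximal weight.
\end{abstract}

\title{Computing coloured pyramid partition generating functions with heaviest dimer covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Lay a row of $n$ bricks at the points $(0,0,0),(2,0,0),\dots,(2n-2,0,0)$, the
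last coordinate measuring depth, and build downwards forever. The brick
$(x,y,h)$ rests on the two bricks $(x\pm1,y,h+1)$ if $h$ is even, and on the two
bricks $(x,y\pm1,h+1)$ if $h$ is odd. We use the terminology of \cite{Sz,Y}.

\begin{definition}
This pile is the \emph{empty room} $\varepsilon_n$. A \emph{pyramid partition of
length $n$} is a finite set of its bricks which contains, along with any brick,
all those resting on it.
\end{definition}

\begin{definition}
Let $\Lambda$ be a subgroup of finite index in
$L=\{(x,y)\in\bbZ^2: x+y\text{ even}\}$. The \emph{colour} of the brick $(x,y,h)$
is the class of $(x,y)$ in $\bbZ^2/\Lambda$. Take a variable $q_j$ for each of
the $\nu$ colours, and let
\[
Z(n;\Lambda)=\sum_{\pi}\prod_j q_j^{\#\{\text{bricks of colour $j$ in }\pi\}},
\]
summed over pyramid partitions of length $n$.
\end{definition}

Write $q=\prod_jq_j$ and $\Mac(x,q)=\prod_{k\ge1}(1-xq^k)^{-k}$. For the
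two-colouring $\Lambda=L$, Young \cite{Y} proved the conjecture of Kenyon and
Szendr\H{o}i that
\begin{equation}\label{eq:young}
Z(n;L)=\Mac(1,q)^2\prod_{k\ge1}(1+q_0^kq_1^{k-1})^{k+n-1}
(1+q_0^kq_1^{k+1})^{\max(k-n+1,0)} .
\end{equation}
Similar products are known when $\Lambda$ is \emph{diagonal}, meaning that it
contains $(1,1)$ or $(1,-1)$; see \cite{YB,N1,BCC}. We treat all the remaining
colourings.

\begin{definition}\label{def:strip1}
For either sign, let $2K_\pm$ be the positive generator of
$\{x\pm y:(x,y)\in\Lambda\}$. A \emph{strip} is a set of colours
$I=\{(x,y): x\pm y\in S\}$, where $S$ is a nonempty proper cyclic interval of
even length in $\bbZ/2K_\pm$. Put
\[
q_I=\prod_{j\in I}q_j,\qquad m_n(I)=\sum_{0\le k\le 2n-2,\ (k,0)\in I}(-1)^k .
\]
\end{definition}

\begin{theorem}\label{thm:main}
If $\Lambda$ is not diagonal, then for every $n\ge1$
\[
Z(n;\Lambda)=F_{m_n}\cdot\Mac(1,q)^{\nu}
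\prod_{\text{strips }I,\ m_n(I)=0}\Mac(q_I,q)\,\Mac(q_I^{-1},q),
\]
where $F_{m_n}$ is the cluster series of Definition~\ref{def:F}.
\end{theorem}

The series $F_{m_n}$ comes from the cluster scattering diagram of \cite{KS,GHKK}.
It is defined by a recursion whose only inputs are $m_n$ and a skew-symmetric
$\nu\times\nu$ integer matrix. It is not given in closed form, and some such
factor is unavoidable: we show in Proposition~\ref{prop:noproduct} that
$Z(1;\Lambda)$ has no product formula like \eqref{eq:young} for any non-diagonal
$\Lambda$. Links between pyramid partitions and cluster transformations go back
to \cite{EF}.

The square lattice plays no special part. Corollary~\ref{cor:crystal} gives the
same formula for the molten crystals \cite{MR} of any consistent brane tiling
whose polygon has an interior lattice point. Both formulas come from a
classification of stable modules, which also settles the \emph{attractor
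conjecture} for these tilings. The notation is explained in
Section~\ref{sec:tilings}.

\begin{theorem}\label{thm:attractor}
Take a consistent brane tiling whose polygon has $b$ boundary lattice points and
$\iota\ge1$ interior lattice points. Its cohomological attractor invariants are
given by
\[
\sum_d\Omega_*(d)x^d=\sum_{j}x^{e_j}
+\bigl(\bbL^{3/2}+(b+\iota-3)\bbL^{1/2}+\iota\bbL^{-1/2}\bigr)\sum_{k\ge1}x^{k\delta}
+\bbL^{1/2}\sum_{\text{strips }I}\ \sum_{k\ge0}x^{1_I+k\delta}.
\]
\end{theorem}

These invariants determine the Donaldson--Thomas invariants of the tiling for
every stability parameter \cite{MP,AB}. Their vanishing was predicted for local
del Pezzo surfaces by Beaujard, Manschot and Pioline \cite{BMP}, and the
prediction was refined and extended by Mozgovoy and Pioline \cite{MP}. The formula
above is Conjecture~3.9 of Descombes \cite{D}, who proved it up to an unknown
self-dual term. The coefficients of $x^{k\delta}$ are known, and we quote them.
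The full formula was proved for local $\bbP^2$ in \cite{BDLP}; for local
$\bbP^1\times\bbP^1$ see \cite{LPR}. The strongest result we know of is that of
Xing \cite{X}, which covers one tiling for each of the five toric del Pezzo
surfaces and one for the surface $\mathrm{PdP}_2$. The only non-diagonal colouring
among these is $\Lambda=2\bbZ^2$.

Those proofs find, case by case, a dimer cover on which every stable module
vanishes, and then count dimensions; in two of Xing's cases the cover is chosen
to maximize a quadratic form. Our argument runs roughly as follows. Given a
dimension vector $d$, weight each arrow by the sum of the entries of $d$ at its
two ends, and take a dimer cover of maximal weight. It carries a two-parameter
family of modules. A length computation forces a stable module of dimension $d$
to map to all of them, and this turns out to be impossible unless the module is
one-dimensional. This handles every $d$ outside the kernel of the Euler form
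(Sections~\ref{sec:weights} and~\ref{sec:noncentral}). For $d$ in the kernel we
pass to a crepant resolution (Section~\ref{sec:central}). Testing modules against
the points of a resolution is an idea familiar from \cite{CI,NN}. The last step,
from stable modules to generating functions, uses the Hall algebra methods of
\cite{J,N2,Bri}.

\section{Brane tilings}\label{sec:tilings}

\begin{definition}
A \emph{brane tiling} is a finite quiver $Q=(Q_0,Q_1,s,t)$ drawn on a torus
$\bbT$, whose faces are discs bounded by oriented cycles of length at least three.
Each arrow $a$ borders one clockwise and one anticlockwise face; deleting $a$
from them leaves paths $p_a^+$ and $p_a^-$. Let $J=\bbC Q/(p_a^+-p_a^-)$. The
tiling is \emph{consistent} if there is $R:Q_1\to\bbR_{>0}$ with
\[
\sum_{a\in f}R_a=2\ \text{ for each face }f,\qquad
\sum_{s(a)=j}(1-R_a)+\sum_{t(a)=j}(1-R_a)=2\ \text{ for each }j\in Q_0 .
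\]
\end{definition}

Thus $J$ is the Jacobian algebra of the potential $W$, the sum of the clockwise
faces minus the anticlockwise ones. Put $\nu=|Q_0|$. Incoming and outgoing arrows
alternate around a vertex $j$; let there be $k_j$ of each.

A \emph{dimer cover} is a set of arrows containing exactly one from each face,
that is, a perfect matching of the dual bipartite graph. A \emph{fractional cover}
is a function $Q_1\to\bbR_{\ge0}$ with sum $1$ on each face; $R/2$ is one. By the
Birkhoff--von Neumann theorem these are the convex combinations of dimer covers.
Subtracting a fixed dimer cover from a fractional cover gives a cocycle, whose
class in $H^1(\bbT,\bbR)$ is the \emph{height}. The heights fill a lattice polygon
$\Delta$. For $I\subseteq Q_0$ we write $\nabla_I(a)=1_I(t(a))-1_I(s(a))$. This is
a coboundary, so it sums to zero on each face.

\emph{Until the end of Section~\ref{sec:crystals}, the tiling is consistent and
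$\Delta$ has an interior lattice point.}

\begin{lemma}\label{lem:loops}
$Q$ has no loops.
\end{lemma}

\begin{proof}
The value of a fractional cover on a loop $a$ would be an integral affine function
of its height, with values in $[0,1]$. It takes the value $R_a/2\in(0,1)$, so it
is not constant. At an interior lattice point it would then be an integer strictly
between $0$ and $1$.
\end{proof}

Modules are finite-dimensional left $J$-modules unless we say otherwise. Let $S_j$
be the one-dimensional module at $j$ and $e_j$ its dimension vector. Let
$\delta=\sum e_j$, and let $J_j$ be the (infinite-dimensional) projective module
spanned by the paths from $j$. A module is \emph{nilpotent} if all its composition
factors are of the form $S_j$. Put
\[
\langle d,e\rangle=\sum_{a\in Q_1}\bigl(d_{t(a)}e_{s(a)}-d_{s(a)}e_{t(a)}\bigr),
\]
and call $d$ \emph{central} if $\langle-,d\rangle=0$. For instance, $\delta$ is
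central. We evaluate forms on modules through their dimension vectors. For a real
linear form $\theta$, a module $M$ is \emph{$\theta$-semistable} if $\theta(M)=0$
and $\theta(N)\le0$ for all submodules $N$. These modules form an abelian category
$\mcC_\theta$ of finite length, whose simple objects are the \emph{$\theta$-stable}
modules.

\begin{definition}
Let $P$ be a dimer cover, and let $c:Q_1\to\bbC^*$ have product $1$ on each face,
so that it has a class $[c]\in H^1(\bbT,\bbC^*)$. The module $E_{P,c}$ has
dimension vector $\delta$; an arrow $a$ acts on it by $0$ if $a\in P$ and by $c_a$
otherwise.
\end{definition}

The submodules of $E_{P,c}$ correspond to the sets $I\subseteq Q_0$ such that every
arrow leaving $I$ is in $P$. In particular its stability does not depend on $c$.
We shall use the following standard facts.

\begin{theorem}\label{thm:quoted}
\textup{(a)} \cite{Bo1,Br,MR} The algebra $J$ is $3$-Calabi--Yau. In particular
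$\Ext^k(M,N)\cong\Ext^{3-k}(N,M)^*$ and
$\sum(-1)^k\dim\Ext^k(M,N)=\langle M,N\rangle$. Two paths are equal in $J$ exactly
when they are homotopic and contain equally many arrows of a fixed dimer cover.
The algebra is finite over its centre $\bbC[Y]$, where $Y$ is the affine toric
threefold of the cone over $\Delta$. The nilpotent modules are those supported at
the torus-fixed point $0\in Y$.

\textup{(b)} \cite{IU1}, \cite[Theorem 1.4]{IU2} Let $\theta'$ vanish on $\delta$
but on no $e$ with $0<e<\delta$. The $\theta'$-stable modules $E_x$ of dimension
$\delta$ are parametrized by a toric crepant resolution $X\to Y$, given by a
unimodular triangulation of $\Delta$. On the open orbit of the divisor $D_p$ of a
lattice point $p$, they are the $E_{P,c}$ for one cover $P$ of height $p$. The
universal module is a sum $\mcL=\bigoplus\mcL_j$ of line bundles, one of which we
take to be trivial, and $-\sum\theta'(e_j)c_1(\mcL_j)$ is ample. The functor
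$\Psi=\mathbf R\Gamma(\mcL\otimes-)$ is a $\bbC[Y]$-linear equivalence from
$D^b(X)$ to the bounded derived category of finitely generated $J$-modules.

\textup{(c)} \cite{Gu,Bo2} Each corner of $\Delta$ is the height of just one dimer
cover. Let $P,P'$ be the covers at the ends of a side of lattice length $K$. Their
symmetric difference consists of $K$ oriented cycles of $Q$, the \emph{zigzags} of
that side. The dual curves in the bipartite graph cut $\bbT$ into $K$ annuli. Each
curve is crossed in one direction by $P$ and in the other by $P'$. Every dimer
cover with height on the side agrees with $P$ off the zigzags.
\end{theorem}

\begin{definition}\label{def:strip2}
A \emph{strip} is a nonempty proper subset of $Q_0$ consisting of the vertices in
some cyclically consecutive annuli of one side of $\Delta$.
\end{definition}

The arrows joining a strip $I$ to its complement form two oriented cycles, so
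$1_I$ is central. Since $Q$ has no loops, a strip has at least two vertices.

Every assertion below can be checked up to a given total dimension. We therefore
fix an arbitrary bound, at least $\nu$, on the total dimension of modules, and call
the vectors of $\bbN^{Q_0}$ within it \emph{bounded}.

\begin{definition}
An \emph{attractor parameter} for the ray through $0\ne d\in\bbN^{Q_0}$ is a linear
form $\theta$ such that, for bounded $e$, the number $\theta(e)$ is zero exactly
when $e\in\bbQ d$, and has the sign of $\langle e,d\rangle$ whenever the latter is
nonzero.
\end{definition}

For such a $\theta$, let $[\mathfrak M^\theta_e]^{\rm vir}$ be the class of the
compactly supported vanishing-cycle cohomology of $\operatorname{Tr}W$ on the stack
of $\theta$-semistable representations of dimension $e$, normalized as in \cite{D}.
The \emph{attractor invariants} on the ray are defined by
\[
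\sum_e[\mathfrak M^\theta_e]^{\rm vir}x^e
=\Exp\Bigl(\sum_{e\neq0}\frac{\Omega_*(e)}{\bbL^{1/2}-\bbL^{-1/2}}\,x^e\Bigr).
\]
They do not depend on the choice of $\theta$ \cite[Theorem 3.7]{MP}, \cite{D}.

\section{The cluster series}

Let $G$ be the pro-unipotent group whose Lie algebra consists of the formal rational
combinations of symbols $\xi^d$, for $0\ne d\in\bbN^{Q_0}$, with
$[\xi^d,\xi^e]=\langle d,e\rangle\xi^{d+e}$. Write $\bq^d=\prod q_j^{d_j}$. For an
integral linear form $m$, the group acts on $\bbQ[[q_j:j\in Q_0]]\,z^m$ through
\[
\xi^d(\bq^ez^m)=\bigl(\langle d,e\rangle+m(d)\bigr)\bq^{d+e}z^m .
\]
Given a real linear form $\theta$, each $g\in G$ factors uniquely as
$g=g^\theta_+g^\theta_0g^\theta_-$, where the logarithms of the factors involve only
the $\xi^d$ with $\theta(d)>0$, $\theta(d)=0$ and $\theta(d)<0$ respectively.

The \emph{initial term} of $g$ on a ray is $g_0^\theta$ for an attractor parameter
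$\theta$ of the ray, taken in bounded degrees. It does not depend on $\theta$, and
there is exactly one $g$ with any prescribed initial terms \cite{KS},
\cite[Proposition 1.20]{GHKK}. One finds $g$ degree by degree: the coefficient of
$\xi^d$ in $\log g_0^\theta$ is its coefficient in $\log g$ plus a polynomial in
coefficients of lower degree.

\begin{definition}\label{def:F}
Let $\gamma\in G$ have initial term $\exp\sum_{k\ge1}(-1)^{k-1}\xi^{ke_j}/k^2$ on
the ray of each $e_j$, and initial term $1$ on all other rays. The \emph{cluster
series} $F_m$ is defined by $\gamma^m_+(z^m)=F_m\,z^m$.
\end{definition}

The element $\gamma$ is the total wall-crossing of the cluster scattering diagram,
and it depends only on the form $\langle-,-\rangle$. For example, the same
definition applied to the quiver $1\to2$ and $m(d)=d_1$ gives $F_m=1+q_1+q_1q_2$.

\section{Weighting the dimers}\label{sec:weights}

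For a weighting $w:Q_1\to\bbR$, let $\partial w$ be the linear form with
$\partial w(e_j)=\sum_{t(a)=j}w_a-\sum_{s(a)=j}w_a$. Every form vanishing on $\delta$
arises in this way. A dimer cover $P$ is \emph{$w$-heaviest} if it maximizes
$\sum_{a\in P}w_a$. It is then also heaviest among fractional covers.

\begin{lemma}\label{lem:heavy}
If $P$ is $w$-heaviest, then $E_{P,c}$ is $\partial w$-semistable.
\end{lemma}

\begin{proof}
If $I$ supports a submodule, then $1_P+\nabla_I$ is nonnegative, and hence is a
fractional cover. Its weight is that of $P$ plus $\partial w(1_I)$. So
$\partial w(1_I)\le0$.
\end{proof}

\begin{definition}
For $d\in\bbN^{Q_0}$, put $w^d_a=d_{s(a)}+d_{t(a)}$. The \emph{defect} of $d$ along
a dimer cover $P$ is
\[
\mu_P(d)=\sum_j(k_j-1)d_j-\sum_{a\in P}w^d_a .
\]
\end{definition}

Since each vertex has as many incoming as outgoing arrows,
$\partial w^d=\langle-,d\rangle$.

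\begin{lemma}\label{lem:defect}
If $d$ is not central and $P$ is $w^d$-heaviest, then $\mu_P(d)<0$.
\end{lemma}

\begin{proof}
By consistency, $R/2$ has weight exactly $\sum_j(k_j-1)d_j$. Choose $j$ with
$\langle e_j,d\rangle\ne0$. As $R$ is positive, $R/2+\lambda\nabla_{\{j\}}$ is a
fractional cover for small $\lambda$ of either sign. Its weight is that of $R/2$
plus $\lambda\langle e_j,d\rangle$, so $R/2$ is not heaviest.
\end{proof}

The next lemma is the reason for introducing the defect.

\begin{lemma}\label{lem:length}
Let $M$ be nilpotent, with $\mu_P(\udim M)<0$. Then for every $c$, at least one of
$\Hom(M,E_{P,c})$ and $\Hom(E_{P,c},M)$ is nonzero.
\end{lemma}

\begin{proof}
Deform $E=E_{P,c}$ to a module $\hat E$ over $\bbC[[\tau]]$ by letting each $a\in P$
act as $\tau c_a$. Every face then acts as $\tau$. Consider the usual complex
$C^\bullet(M)$ of free $\bbC[[\tau]]$-modules, in degrees $0$ to $3$:
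\[
\bigoplus_j\Hom(M_j,\hat E_j)\to\bigoplus_a\Hom(M_{s(a)},\hat E_{t(a)})\to
\bigoplus_a\Hom(M_{t(a)},\hat E_{s(a)})\to\bigoplus_j\Hom(M_j,\hat E_j).
\]
With paths composed from right to left, its differentials are
\begin{gather*}
f\mapsto\bigl(\hat E_af_{s(a)}-f_{t(a)}M_a\bigr)_a,\qquad
\phi\mapsto\Bigl(\sum_{p_a^+=ubv}\hat E_u\phi_bM_v-\sum_{p_a^-=ubv}\hat E_u\phi_bM_v\Bigr)_a,\\
\psi\mapsto\Bigl(\sum_{t(a)=j}\hat E_a\psi_a-\sum_{s(a)=j}\psi_aM_a\Bigr)_j ,
\end{gather*}
where $b$ denotes an arrow. The complex is exact as a functor of $M$. Modulo $\tau$,
its cohomology is $\Hom(M,E)$ in degree $0$ and $\Hom(E,M)^*$ in degree $3$.

For $M=S_j$ the terms have ranks $1,k_j,k_j,1$. Let $C'$ be the subcomplex generated
by $1$ in degree $0$, by $\hat E_b$ in the summand of each outgoing arrow $b$, by
$\tau/\hat E_a$ in the summand of each incoming arrow $a$, and by $\tau$ in degree
$3$. In these bases $C'$ is the cochain complex of a $k_j$-gon, augmented at both
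ends, so it is exact. Suppose that $P$ contains $r$ outgoing and $r'$ incoming arrows
at $j$. The terms of $C^\bullet(S_j)/C'$ have lengths $0,r,k_j-r',1$, with
alternating sum $\mu_P(e_j)$.

By induction along a composition series, the cohomology of $C^\bullet(M)$ has finite
length, and
\[
\sum_k(-1)^k\operatorname{length}H^k(C^\bullet(M))=\mu_P(\udim M)<0 .
\]
So $H^1$ or $H^3$ is nonzero. In the first case $H^1$ has $\tau$-torsion, which gives
$\Hom(M,E)\ne0$. In the second, $\Hom(E,M)^*=H^3/\tau H^3\ne0$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $A$ be a nilpotent proper submodule of $E_{P,c}$, and suppose that
$\langle N,A\rangle\le0$ for all submodules $N\subseteq A$. Then $A$ is a direct sum
of modules $S_j$.
\end{lemma}

\begin{proof}
Let $I$ be the support of $A$. Call an arrow \emph{internal} if both its ends are in
$I$, and call a face \emph{mixed} if it has vertices both in and outside $I$. A mixed
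face contains an arrow leaving $I$, and this must be its arrow of $P$. So the
internal arrows of a mixed face act nontrivially on $A$.

Suppose there is an internal arrow. Then some internal arrow $a$ lies on a mixed face.
Otherwise the faces with all vertices in $I$ would form a nonempty set closed under
adjacency, forcing $I=Q_0$. Say the mixed face is clockwise; the other case is the
same. Let $N$ be the submodule generated at $t(a)$, and $I'$ its support. As $A$ is
nilpotent, $s(a)\notin I'$. Now
\[
\langle N,A\rangle=\sum_{b\text{ internal}}\nabla_{I'}(b).
\]
Group the terms by clockwise faces. A face with all vertices in $I$ contributes $0$.
On a mixed face every term is nonnegative, since an arrow acting nontrivially cannot
leave $I'$. The term of $a$ is $1$. So $\langle N,A\rangle>0$, a contradiction.
\end{proof}

\section{Non-central dimension vectors}\label{sec:noncentral}

Fix $0\neq d\in\bbN^{Q_0}$ whose ray contains neither $\delta$ nor any $e_j$. For the
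moment $d$ may be central. Let $V=\bbQ d+\bbQ\delta$. Choose a real linear form $\eta$
whose rational zeros are exactly $V$, and linear forms $\alpha,\beta$ such that
$e=\alpha(e)d+\beta(e)\delta$ for $e\in V$. Put
\begin{equation}\label{eq:params}
\theta_0=\langle-,d\rangle+\epsilon\eta,\qquad
\theta=\theta_0+\epsilon^2\beta,\qquad
\theta'=\theta_0-\epsilon^2\alpha .
\end{equation}
We take $\epsilon>0$ so small that the sign of each form on a bounded vector is that
of its first nonzero term. Then $\theta$ is an attractor parameter for $d$, the form
$\theta'$ is as in Theorem~\ref{thm:quoted}(b), and the bounded zeros of $\theta_0$
lie in $V$. A module semistable for $\theta$ or $\theta'$ is also semistable for
$\theta_0$ and for $\langle-,d\rangle$.

\begin{lemma}\label{lem:maps}
Let $M$ be $\theta$-stable, and let $E$ be $\theta'$-semistable of dimension $\delta$.
Then $\Hom(E,M)=0$, and every nonzero map $M\to E$ is injective or surjective.
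\end{lemma}

\begin{proof}
The image $A$ of a map in either direction is $\theta_0$-semistable, so $\udim A\in V$.
If $A$ is a quotient of $E$ and a submodule of $M$, then $\alpha(A)\le0$ and
$\beta(A)\le0$, so $A=0$. If $A$ is a quotient of $M$ and a submodule of $E$, then
$\alpha(A)\ge0$ and $\beta(A)\ge0$. When $A\ne E$, some entry of $\udim A$ is zero,
and so $\beta(A)=0$. Then $\theta(A)=0$, and stability gives $A=0$ or $A\cong M$.
\end{proof}

\begin{proposition}\label{prop:key}
Let $M$ be nilpotent and $\theta$-stable, and suppose that the modules $E_{P,c}$ are
$\theta'$-semistable. Then $\Hom(M,E_{P,c})=0$ for all but finitely many classes $[c]$.
\end{proposition}

\begin{proof}
If $M$ were a proper submodule of $E_{P,c}$, then Lemma~\ref{lem:sub} would apply,
because $\udim M$ is a positive multiple of $d$. Being stable, $M$ would be some $S_j$,
and we have excluded those rays. So every nonzero map $M\to E_{P,c}$ is surjective. We
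may assume that there is such a map; then $E_{P,c}$ is nilpotent for all $c$. By the
Jordan--H\"older theorem in $\mcC_{\theta_0}$, the module $M$ has only finitely many
$\theta_0$-stable quotients up to isomorphism. It is therefore enough to find a
$\theta_0$-stable quotient of $E_{P,c}$ which determines $[c]$.

An arrow $b\in P$ is homotopic to the reverse of $p_b^+$, which avoids $P$. So every
class in $H_1(\bbT)$ is represented by a closed walk avoiding $P$, in which arrows may
be traversed either way. Holonomy along such walks recovers $[c]$ from $E_{P,c}$. If
$E_{P,c}$ is $\theta_0$-stable, we are done.

Otherwise it has a proper $\theta_0$-stable submodule $A$, whose support we may choose
independently of $c$. We have $\udim A\in V$ and $\alpha(A)\ge0$. So
$\langle N,A\rangle=\alpha(A)\langle N,d\rangle\le0$ for all $N\subseteq A$, and
Lemma~\ref{lem:sub} gives $A=S_i$ for some $i$. Thus $V=\bbQ e_i+\bbQ\delta$. No nonzero
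proper submodule of $E_{P,c}/S_i$ has its dimension vector in $V$, so this quotient is
$\theta_0$-stable.

It remains to see that our walks can be made to avoid $i$. All arrows out of $i$ are in
$P$, so a walk avoiding $P$ passes through $i$ along two incoming arrows. Two consecutive
incoming arrows are separated by an outgoing arrow $b$, and they are the last arrows of
$p_b^+$ and $p_b^-$. These paths avoid $P$, so they meet $i$ only at their ends. They
are homotopic, so they give a detour around $i$.
\end{proof}

\begin{theorem}\label{thm:vanish}
If $d$ is not central, then there are no nonzero $\theta$-semistable modules of bounded
dimension.
\end{theorem}

\begin{proof}
Otherwise there is a $\theta$-stable module $M$. By Schur's lemma it is supported at one
point of $Y$. If this point were not $0$, all the groups $\Ext^k(S_j,M)$ would vanish and
$d$ would be central. So $M$ is nilpotent.

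Write $\theta'=\partial w$ with $w=w^d+\epsilon w'+\epsilon^2w''$, where
$\partial w'=\eta$ and $\partial w''=-\alpha$. Let $P$ be $w$-heaviest. For small
$\epsilon$ it is also $w^d$-heaviest, so $\mu_P(\udim M)<0$ by Lemma~\ref{lem:defect}. By
Lemma~\ref{lem:heavy} the modules $E_{P,c}$ are $\theta'$-semistable.
Lemmas~\ref{lem:length} and~\ref{lem:maps} now give $\Hom(M,E_{P,c})\ne0$ for every $c$,
contradicting Proposition~\ref{prop:key}.
\end{proof}

\section{Central dimension vectors}\label{sec:central}

We now use the resolution $X$ of Theorem~\ref{thm:quoted}(b). Its compact irreducible
surfaces are the $D_p$ with $p$ interior to $\Delta$, and they lie over $0\in Y$. By a
\emph{curve} we mean a compact irreducible curve $C\subset X$. Its \emph{class} is the
vector $[C]=(\chi(\mcL_j|_C))_j$. The $\mcL_j$ generate $K(X)$, and hence the Picard
group, so $[C]$ modulo $\delta$ determines the numerical equivalence class of $C$.

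\begin{lemma}\label{lem:sheaf}
Let $M$ have central dimension vector. Suppose that $\Hom(E_x,M)=0$ for all $x\in X$, and
that $\Sigma=\{x:\Hom(M,E_x)\ne0\}$ has dimension at most one. Then $\mcF=\Psi^{-1}(M)$ is
a sheaf with support $\Sigma$ and with no nonzero subsheaf of dimension zero.
\end{lemma}

\begin{proof}
The complex $\mcF$ has compact support. By duality, the groups
$\Hom(\mcF,\mcO_x[k])=\Ext^k(M,E_x)$ vanish unless $0\le k\le2$. So $\mcF$ is locally a
complex of free modules in degrees $-2,-1,0$, with torsion cohomology. Hence
$H^{-2}(\mcF)=0$. The sheaf $H^{-1}(\mcF)$ embeds locally in a module of projective
dimension at most one, so it is zero or pure of dimension two. The support of $H^0(\mcF)$
is $\Sigma$.

Let $D$ be the effective compact divisor underlying $H^{-1}(\mcF)$. By Riemann--Roch,
$D\cdot C=\pm\langle[C],M\rangle=0$ for every curve $C$. A nonzero effective exceptional
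divisor is negative on some contracted curve, so $D=0$. Thus $\mcF$ is a sheaf. Finally
$\Hom(\mcO_x,\mcF)=\Hom(E_x,M)=0$.
\end{proof}

\begin{corollary}\label{cor:delta}
Let $\theta=\theta'$ be an attractor parameter for $\delta$. In bounded dimension, $\Psi$
identifies $\mcC_\theta$ with the category of zero-dimensional sheaves on $X$.
\end{corollary}

\begin{proof}
A stable module other than the $E_x$ would have no nonzero maps to or from any $E_x$. By
Lemma~\ref{lem:sheaf} it would be zero.
\end{proof}

Now let $d$ be as in Section~\ref{sec:noncentral} and central, and use the parameters
\eqref{eq:params}. Every vector of $V$ is central, and $X$ does not depend on the small
number $\epsilon$. Ampleness gives $\theta'([C])<0$ for all curves $C$. Letting
$\epsilon\to0$, we get
\begin{equation}\label{eq:nef}
\eta([C])\le0,\quad\text{with equality exactly when }[C]\in V .
\end{equation}

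\begin{lemma}\label{lem:curve}
Suppose that some curve has class in $V$. Then there is a boundary lattice point $u$ such
that $D_u\cong\bbP^1\times\bbA^1$ is the zero section of an open subset
$U\cong T^*\bbP^1\times\bbA^1$ of $X$, and every curve with class in $V$ is one of the
fibres $C_\tau=\bbP^1\times\{\tau\}$. The coordinate $\tau$ lies in $\bbC[Y]$, and some
divisor has degree $1$ on $C_\tau$.
\end{lemma}

\begin{proof}
Any curve is numerically an effective sum of torus-invariant curves. So by \eqref{eq:nef}
some invariant curve $C$ has class in $V$. Since $[C]$ is central, $D_p\cdot C=0$ for all
interior $p$. Let $C$ correspond to the edge $uv$ between the triangles $uvw$ and $uvw'$.
Then $D_w\cdot C=D_{w'}\cdot C=1$ and
\[
w+w'+ru+r'v=0,\qquad r=D_u\cdot C,\quad r'=D_v\cdot C,\quad r+r'=-2 .
\]
Say $r\le r'$. Then $w$, $w'$ and $u$ are on the boundary of $\Delta$.

If $r\le-3$, then $u$ is interior to the triangle $ww'v$, which is impossible. If
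$r=r'=-1$, then all four points are on the boundary, and in suitable coordinates they are
the corners of $[0,1]^2$. Up to symmetry, an interior lattice point of $\Delta$ has
coordinates $x\ge2$ and $y\ge1$. Then $\Delta$ contains a point with both coordinates
greater than $1$, which makes $(1,1)$ interior. This is again impossible.

So $r=-2$, and $w,u,w'$ are consecutive points on a side. Our two triangles are the only
ones containing $u$, and they define $U$. The function $\tau$ is the character given by
lattice distance from that side. Finally, $V/\bbQ\delta$ is one-dimensional, so any curve
with class in $V$ is numerically a positive multiple of $C$. It is thus negative on $D_u$,
and must lie in $D_u$.
\end{proof}

\begin{proposition}\label{prop:line}
Suppose there is a $\theta$-stable module of bounded dimension. Then, for some integer $r$,
the functor $H\mapsto\Psi(\mcO_{\bbP^1}(r)\boxtimes H)$ is an equivalence from
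finite-dimensional $\bbC[\tau]$-modules to $\mcC_\theta$, in bounded dimension.
\end{proposition}

\begin{proof}
Let $M$ be stable. If it is not nilpotent, it has no nonzero maps to the $E_x$ over $0$. If
it is nilpotent, Proposition~\ref{prop:key} shows that it has none to the general point of
a compact divisor. With Lemma~\ref{lem:maps}, this verifies the hypotheses of
Lemma~\ref{lem:sheaf}, so $\mcF=\Psi^{-1}(M)$ is a sheaf of pure dimension one. Modulo
$\delta$, the vector $\udim M$ is a positive combination of the classes of the components
of its support. By \eqref{eq:nef} these classes lie in $V$, so Lemma~\ref{lem:curve}
applies.

The endomorphisms of $\mcF$ are scalars, and the ideal of each $C_\tau$ is generated by
regular functions on $U$. Hence $\mcF$ is a vector bundle on one $C_\tau$, and then a line
bundle $\mcO_{C_\tau}(r)$. Only one $r$ puts $d_0=[C_\tau]+r\delta$ on the ray of $d$. So
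every stable module is one of the $M_\tau=\Psi(\mcO_{C_\tau}(r))$.

These form a family of modules over $\bbA^1$, since the degrees of the $\mcL_j$ on $C_\tau$
are constant. Stability is open and torus-invariant, so $M_\tau$ is stable for all
$\tau\ne0$. The moduli space of semistable modules is projective over the affine quotient
\cite{K}, so these modules have a semistable limit as $\tau\to0$. The limit has dimension
$d_0$, so it is stable, and the central element $\tau$ acts on it by zero. It is therefore
$M_0$. Thus the stable modules are exactly the $M_\tau$.

On $T^*\bbP^1$, the sheaf $\mcO_{\bbP^1}(r)$ has scalar endomorphisms and no
self-extensions. By the K\"unneth formula our functor is bijective on $\Hom$ and on
$\Ext^1$. Its image is thus closed under extensions, and so is all of $\mcC_\theta$.
\end{proof}

It remains to decide which vectors $d_0$ occur.

\begin{lemma}\label{lem:annuli}
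Let $P,P'$ be the covers at the ends of a side of $\Delta$. If every arrow leaving
$I\subseteq Q_0$ lies in $P\cup P'$, then $I$ is a union of annuli of that side.
\end{lemma}

\begin{proof}
The function $\frac12(1_P+1_{P'}+\nabla_I)$ is a fractional cover with height on the side.
So it is a convex combination of dimer covers with heights on the side. By
Theorem~\ref{thm:quoted}(c), $\nabla_I$ vanishes off the zigzags.
\end{proof}

\begin{proposition}\label{prop:rays}
A $\theta$-stable module of bounded dimension exists if and only if the ray of $d$ contains
a bounded vector $1_I+k\delta$ with $I$ a strip and $k\in\bbN$. In that case
$d_0=1_I+k\delta$.
\end{proposition}

\begin{proof}
Suppose that the $M_\tau$ exist. The module $M_1$ maps nontrivially to $E_x$ for all
$x\in C_1$, and has finitely many $\theta_0$-stable quotients. So for general $x\in C_1$,
the module $E_x$ has a proper $\theta_0$-stable submodule. Let $I$ be its support, so that
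$1_I\in V$. The point $x$ lies in the open orbit of $D_u$, so the arrows vanishing on $E_x$
form a cover whose height is on a side. By Lemma~\ref{lem:annuli}, $I$ is a union of annuli.
They are consecutive because stable modules are indecomposable, so $I$ is a strip. Now
$d_0\equiv\lambda1_I$ modulo $\delta$ for some integer $\lambda$, which divides the degree
of every line bundle on $C_1$. Hence $\lambda=\pm1$. The complement of a strip is a strip,
so $d_0$ has the required form.

Conversely, let $d=1_I+k\delta$, and let $P,P'$ be the covers at the ends of the side of $I$.
We build a module. At each vertex of $I$ put the space of polynomials in $\zeta$ of degree at
most $k$; at the other vertices put those of degree less than $k$. Let the arrows of
$P\cap P'$ act by zero, and the arrows outside $P\cup P'$ by the identity. On each zigzag we
choose one direction of crossing, and let the arrows crossing the other way act by zero.
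\begin{itemize}
\item On the two zigzags bounding $I$, choose the direction into $I$. The arrows act by
multiplication by $1$ on one zigzag and by $\zeta$ on the other.
\item Any other zigzag cuts $I$, or its complement, into two parts. On them $\eta$ takes
opposite nonzero values. Choose the direction into the negative part, and use the identity.
\end{itemize}
The relations hold. If $a\notin P\cup P'$, both paths $p_a^\pm$ act by zero. If
$a\in P\cap P'$, both act by the identity. If $a$ is on a zigzag, both act as the arrows of
that zigzag which cross opposite to $a$.

By Lemma~\ref{lem:annuli}, a submodule $N$ has the same subspace at all vertices of an
annulus. Summation by parts writes $\eta(N)$ as a sum over the zigzags of the second kind.
Each term is the negative value of $\eta$ used above, times the increase in the dimension of
$N$ across the zigzag in the chosen direction. So $\eta(N)\le0$. If equality holds, then $N$
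has one subspace $H$ on $I$ and one subspace $H'$ elsewhere, with $H'+\zeta H'\subseteq H$.
For $N\ne0$ this gives $\dim H>\dim H'$, and so
\[
\beta(N)=\dim H'-k(\dim H-\dim H')\le\dim H'-k\le0 .
\]
Our module is therefore $\theta$-semistable. Its dimension vector is primitive, so it is
stable.
\end{proof}

Let us collect what we have found. The first case below holds because $Q$ has no loops.

\begin{theorem}\label{thm:classify}
Each ray has an attractor parameter $\theta$ for which $\mcC_\theta$ is, in bounded dimension,
\begin{enumerate}
\item the category of direct sums of copies of $S_j$, on the ray of $e_j$;
\item the category of zero-dimensional sheaves on $X$, on the ray of $\delta$;
\item the category of finite-dimensional $\bbC[\tau]$-modules, with simple objects of
dimension $1_I+k\delta$, on the ray of such a vector ($I$ a strip, $k\in\bbN$);
\item zero, on every other ray.
\end{enumerate}
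\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:attractor}]
In case (4) the critical locus is empty and the invariants vanish. In case (1) they are those
of a single vertex without arrows: $\Omega_*(e_j)=1$, and zero on higher multiples. In case
(2) they have the known value $\bbL^{-3/2}[X]$, which is the stated coefficient; see
\cite{BBS}, \cite[Remark 5.2]{MP} and \cite[Theorem 3.8]{D}.

In case (3), the functor of Proposition~\ref{prop:line} is defined in families. It gives a
morphism from $[\mathfrak{gl}_l/GL_l]$ to the critical stack in dimension $ld_0$, which is
bijective on points, automorphism groups and tangent spaces. The source is smooth, so the
target has dimension equal to that of its tangent complex and is smooth too. The morphism is
then an isomorphism, and $\operatorname{Tr}W$ is Morse--Bott. Its vanishing cycles form a
local system of rank one, which is trivial because the stack is simply connected. The virtual
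class is therefore $[\mathfrak{gl}_l]/[GL_l]$. Euler's identity
\[
\sum_{l\ge0}\frac{[\mathfrak{gl}_l]}{[GL_l]}\,x^l
=\Exp\Bigl(\frac{\bbL^{1/2}x}{\bbL^{1/2}-\bbL^{-1/2}}\Bigr)
\]
gives $\Omega_*(d_0)=\bbL^{1/2}$, and zero on higher multiples.
\end{proof}

\section{Counting crystals}\label{sec:crystals}

To turn Theorem~\ref{thm:classify} into a generating function we need Joyce's integration map
\cite{J}, in the version with unweighted Euler characteristics $\chi$ explained in \cite{Bri}.
It applies to $J$ because of the formula for $\langle M,N\rangle$ in
Theorem~\ref{thm:quoted}(a). Let $\mathcal H$ be the completed motivic Hall algebra of
$J$-modules, with the submodule on the left in products. Let $\sigma_m$ multiply its part of
degree $d$ by $\bbL^{m(d)}$.

\begin{theorem}[\cite{J,Bri}]\label{thm:hall}
There is a homomorphism $\int$ from a subgroup of $\mathcal H^\times$ to $G$ with the following
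properties.
\begin{enumerate}
\item Let $\mcC$ consist of the modules whose Harder--Narasimhan factors, for a slope
$\theta(N)/\dim N$, have slopes in a given interval. Then $\int1_\mcC$ is defined, and its
logarithm involves only vectors with slope in that interval.
\item Suppose that $\sigma_m(1_\mcC)=\sum_d[B_d]*1_\mcC$, where $B_d$ is a variety carrying a
family of modules of dimension $d$. Then $(\int1_\mcC)(z^m)=z^m\sum_d\chi(B_d)\bq^d$.
\end{enumerate}
\end{theorem}

Let $g$ be the integral of the category of all modules. By the Harder--Narasimhan filtration,
$g_0^\theta=\int1_{\mcC_\theta}$ and $g_+^\theta g_0^\theta=\int1_{\mcT_\theta}$, where
$\mcT_\theta$ consists of the modules all of whose quotients $N$ satisfy $\theta(N)\ge0$.

\begin{lemma}\label{lem:g}
We have $g=\gamma\kappa$, where $\kappa$ is the central element
\[
\kappa=\exp\sum_{l\ge1}\frac1{l^2}\Bigl(\nu\sum_{k\ge1}\xi^{lk\delta}
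+\sum_{\text{strips }I}\ \sum_{k\ge0}\xi^{l(1_I+k\delta)}\Bigr).
\]
\end{lemma}

\begin{proof}
We compute the initial terms of $g$. An element $\exp\sum c_d\xi^d$ supported on one ray
multiplies $z^m$ by $\exp\sum c_dm(d)\bq^d$. So it is determined by its action for the forms
$m(d)=d_i$. For such an $m$, the class $\sigma_m(1_{\mcC_\theta})$ counts modules
$M\in\mcC_\theta$ together with a vector of $M_i$. The vector lies in a smallest subobject of
$M$ in $\mcC_\theta$. Hence Theorem~\ref{thm:hall}(2) applies, with $B_d$ the space of pairs
for which this subobject is $M$.

In case (1) of Theorem~\ref{thm:classify}, with $i=j$, we get $1+q_j$. In case (2) the $B_d$
are the Hilbert schemes of points on $X$. They give $\Mac(1,q)^{\chi(X)}$ by \cite{Ch}, and
$\chi(X)=\operatorname{rank}K(X)=\nu$. In case (3) the $B_d$ parametrize the finite quotients
of a free $\bbC[\tau]$-module of rank $m(d_0)$. Counting monomial quotients gives
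$(1-\bq^{d_0})^{-m(d_0)}$. In case (4) we get $1$.

Multiplying by a central element multiplies each initial term by the part of that element on
the same ray. So $g$ and $\gamma\kappa$ have the same initial terms.
\end{proof}

\begin{definition}
A \emph{room} is a finitely generated $J$-module $T$ with $\Ext^1(T,T)=0$ which has a resolution
$0\to T^{-1}\to T^0\to T\to0$ by finite sums of the modules $J_j$. Its \emph{weight} is the
linear form
\[
m(M)=\dim\Hom(T^0,M)-\dim\Hom(T^{-1},M)=\dim\Hom(T,M)-\dim\Ext^1(T,M).
\]
\end{definition}

\begin{theorem}\label{thm:room}
Let $T$ be a room of weight $m$, and write $m_+=\max(m,0)$. Let $\Quot(T,d)$ be the scheme of
quotients of $T$ of dimension $d$. Then
\[
\sum_d\chi(\Quot(T,d))\bq^d=F_m\prod_{k\ge1}(1-q^k)^{-\nu\,m_+(k\delta)}
\prod_{\text{strips }I}\ \prod_{k\ge0}(1-q_Iq^k)^{-m_+(1_I+k\delta)} .
\]
\end{theorem}

\begin{proof}
We follow the method of \cite{N2}. The condition $\Ext^1(T,M)=0$ passes to quotients and
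extensions, and holds for quotients of sums of copies of $T$. We claim that it defines $\mcT_m$.
It clearly implies $M\in\mcT_m$. Conversely, let $M\in\mcT_m$, and let $M'$ be the sum of the
images of all maps $T\to M$. Then $\Ext^1(T,M')=0$, whence $\Hom(T,M/M')=0$. As $m(M/M')\ge0$,
we get $\Ext^1(T,M/M')=0$, and so $\Ext^1(T,M)=0$.

Thus $\sigma_m(1_{\mcT_m})$ counts maps $T\to M$ with $M\in\mcT_m$. Taking image and cokernel
gives
\[
\sigma_m(1_{\mcT_m})=\sum_d[\Quot(T,d)]*1_{\mcT_m}.
\]
So our series, times $z^m$, equals $g_+^mg_0^m(z^m)=g_+^m(z^m)$. By Lemma~\ref{lem:g} this is
$\gamma_+^m\kappa_+^m(z^m)$. The element $\kappa_+^m$ multiplies $z^m$ by the stated product, and
multiplication by a central monomial commutes with the action of $G$.
\end{proof}

The classes of paths from a vertex $i$ form a basis of $J_i$. A \emph{molten crystal} at $i$ is a
finite set of such classes which is closed under taking initial subpaths \cite{MR}. We colour a
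path by its endpoint.

\begin{corollary}\label{cor:crystal}
The coloured generating function of the molten crystals at $i$ is
\[
F_m\cdot\Mac(1,q)^\nu\prod_{\text{strips }I\not\ni i}\Mac(q_I,q)\,\Mac(q_I^{-1},q),
\qquad\text{where }m(d)=d_i .
\]
\end{corollary}

\begin{proof}
Take $T=J_i$. By Theorem~\ref{thm:quoted}(a), distinct path classes have distinct characters under
the torus which rescales the arrows and preserves the relations. So the fixed points of
$\Quot(T,d)$ are the molten crystals, and they are counted by its Euler characteristic. Now pair
each strip with its complement in Theorem~\ref{thm:room}.
\end{proof}

\section{The generating function for length $n$}

We return to pyramids. Let $Q$ have vertex set $\bbZ^2/\Lambda$, with arrows from $(x,y)$ to
$(x\pm1,y)$ when $x+y$ is even, and to $(x,y\pm1)$ when $x+y$ is odd. Its faces are the unit
squares, and it is consistent with $R\equiv\frac12$. Its zigzags are the staircases running between
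adjacent diagonals, and their directions alternate from one staircase to the next. An annulus thus
consists of two adjacent diagonals, and Definitions~\ref{def:strip1} and~\ref{def:strip2} agree.

\begin{lemma}
The polygon of $Q$ has an interior lattice point if and only if $\Lambda$ is not diagonal.
\end{lemma}

\begin{proof}
Averaging a fractional cover over $L/\Lambda$ does not change its height. Measuring heights from the
cover formed by the westward arrows, we find that $\Delta$ is the square of linear forms $\phi$ with
$\phi(1,1),\phi(1,-1)\in[0,1]$. Its lattice points are the forms integral on $\Lambda$. So an interior
lattice point amounts to a character of $L/\Lambda$ which is nontrivial on both $(1,1)$ and $(1,-1)$.
A group is never the union of two proper subgroups, so such a character exists exactly when neither
vector lies in $\Lambda$.
\end{proof}

Let $T_n$ be the $J$-module whose basis is the set of bricks of $\varepsilon_n$, each placed at the
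vertex given by its colour. An arrow sends a brick to the brick on which it rests in that direction.

\begin{lemma}
$T_n$ is a room of weight $m_n(d)=\sum_{k=0}^{2n-2}(-1)^kd_{(k,0)}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:quoted}(a), the bricks at or below a given brick of colour $j$ span a copy of $J_j$.
Consider
\[
0\to\bigoplus_{k=1}^{n-1}J_{(2k-1,0)}\to\bigoplus_{k=0}^{n-1}J_{(2k,0)}\to T_n\to0,
\]
where the first map takes the difference of the two arrows into $(2k-1,0)$. A brick $(x,y,h)$ of
$\varepsilon_n$ lies at or below $(2k,0,0)$ exactly when $|x-2k|\le\lceil h/2\rceil$, and these $k$ form
an interval. It lies at or below $(2k-1,0,1)$ exactly when $k-1$ and $k$ are both in the interval. The
part of the sequence belonging to this brick is therefore the augmented chain complex of a path, which
is exact.

Hence $\Ext^1(T_n,T_n)$ is the cokernel of
$\bigoplus_k(T_n)_{(2k,0)}\to\bigoplus_k(T_n)_{(2k-1,0)}$. This map is a direct sum of pieces indexed by
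$\lambda\in\Lambda$ and an even depth $h$. Each piece involves only the bricks of depths $h$ and $h+1$ in
the window of positions $\lambda+(k,0)$, $0\le k\le2n-2$. The bricks of these depths on the whole
horizontal line through $\lambda$, if there are any, form a chain $u_0,v_1,u_1,\dots,v_r,u_r$. Here the
$v_i$ have depth $h$, and $r=n+h/2$. The piece sends $v_i$ to $\pm(u_{i-1}-u_i)$, omitting terms outside
the window.

The window is too short to contain both $u_0$ and $u_r$; say it misses $u_r$. The end positions of the
window have the parity of the $v_i$. So whenever it contains $u_i$, it contains $v_{i+1}$. The piece is
thus surjective, by triangularity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The module $T_n$ is graded by $(x,y,h)$, with one-dimensional pieces. The fixed points of the corresponding
torus on $\Quot(T_n,d)$ are the pyramid partitions with $d_j$ bricks of colour $j$. So $Z(n;\Lambda)$ is the
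series of Theorem~\ref{thm:room}. We have $m_n(\delta)=1$. Along the line $y=0$, membership of a strip $I$ can
change only at every second step. So all the terms of $m_n(I)$ cancel in pairs, except for the first or the
last, and $m_n(I)\in\{0,1\}$. Exactly one of $I$ and its complement has $m_n=0$. If it is $I$, the two strips
contribute $\Mac(q_I,q)$ and $\Mac(q_I^{-1},q)$.
\end{proof}

It is instructive to compare with \eqref{eq:young}, where the exponents are the values of $\max(m_n,0)$ on
$(k,k-1)$ and $(k,k+1)$. Those factors come from a curve with $r=r'=-1$, as in \cite{NN}; this is the case
that an interior lattice point rules out in Lemma~\ref{lem:curve}. Finally, we show that the cluster factor
cannot be traded for a product of the same kind.

\begin{proposition}\label{prop:noproduct}
If $\Lambda$ is not diagonal, then $Z(1;\Lambda)$ is not of the form $\prod_d(1-\bq^d)^{c_d}$ with $|c_d|$
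bounded by a polynomial in $d$.
\end{proposition}

\begin{proof}
Set the variables for the colours of $(0,0)$ and $(\pm1,0)$ equal to $\tau$, and all the others to $0$. The
bricks of depth $2$ lie at $(\pm1,\pm1)$ and so get weight $0$. The series becomes $1+\tau(1+\tau)^2$. This
cubic has a root in $(-2,-1)$, and its roots have product $-1$, so it has a zero in the open unit disc. A
product with polynomially bounded exponents has none.
\end{proof}

\section{Future Work}

We close with three questions that our argument leaves open.

\begin{enumerate}
\item The conjecture of \cite{BMP} also concerns non-toric del Pezzo surfaces, and one can pose it for any
three-dimensional non-commutative crepant resolution. Our proof of Lemma~\ref{lem:sub} needs the point modules
to be one-dimensional at each vertex. What should replace it in general?

\item Theorem~\ref{thm:main} asks for a bijective proof. Can a pyramid partition be split into a broken line in
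the sense of \cite{GHKK} and a tuple of plane partitions, perhaps by dimer shuffling with periodic weights?

\item Young \cite{Y} proposed counting pyramid partitions with infinite legs. For non-diagonal colourings this
seems to require a version of Theorem~\ref{thm:room} for modules that are not rooms.
\end{enumerate}

\end{document}
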